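\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Embedded multi-hump solitons for the third-order NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cubic NLS equation with third-order dispersion has exponentially localized solitary waves, as numerical and formal studies have indicated since the 1990s. Every such wave is embedded in the continuous spectrum. We treat the whole Kodama--Hasegawa family, which includes self-steepening terms, and show that:
1) the third-order NLS, and every equation of the family not reducible to a complex modified KdV equation, has solitary waves with any prescribed number $N\ge2$ of humps;
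2) these waves can be arbitrarily small in $H^1$;
3) the only equations of the family without solitary waves are the defocusing complex modified KdV equations.
The waves are obtained by confining the resonant oscillation between the humps. The proof needs neither a formula for its amplitude nor computer assistance.
\end{abstract}

\maketitle

\section{Introduction}

Optical pulses near the zero-dispersion wavelength of a fibre, and packets of water waves near a caustic, are modelled by the third-order nonlinear Schr\"odinger equation (TNLS)
\begin{equation}\label{tnls}
i\phi_t+\phi_{xx}+|\phi|^2\phi=i\phi_{xxx}.
\end{equation}
A real cubic polynomial always has a real root. Hence a solitary wave of \eqref{tnls} resonates with a linear wave, whatever its speed and frequency: it is an \emph{embedded soliton} \cite{YMK}. The ordinary NLS soliton is known to shed radiation under the influence of the last term \cite{WCL}, and the usual minimization methods do not apply.

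Localized solutions with several humps were nevertheless computed at isolated parameter values by Akylas and Kung \cite{AK} and by Klauder, Laedke, Spatschek and Turitsyn \cite{KLST}. Calvo and Akylas \cite{CA} explained them by formal exponential asymptotics, as bound states of radiating pulses, and predicted infinite sequences of them, including states with three or more humps. Yang and Akylas \cite{YA} arranged them in continuous families and tested their stability numerically. To our knowledge, the existence of even one solitary wave of \eqref{tnls} has not been proved. When the self-steepening terms of Kodama and Hasegawa \cite{KH} are added, explicit solitons exist for some coefficients \cite{GSB}, but these do not include the case \eqref{tnls}.

In dynamical terms one looks for homoclinic orbits to a saddle-centre. Mielke, Holmes and O'Reilly \cite{MHO} showed that the rotation of the centre variable produces multi-round orbits when a given homoclinic loop is perturbed. In singular limits no loop is given, and the closest results go through an exponentially small splitting and its Stokes constant. Baldom\'a, Giralt and Guardia \cite{BGG} obtained in this way two-round orbits in the restricted three-body problem, with a computer-assisted proof that the constant is nonzero \cite{BCGG}. One-round orbits of certain real fourth-order equations are studied in \cite{BGP,BGLP}.

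In this paper we prove that the multi-hump waves exist, and we decide exactly which Kodama--Hasegawa equations have solitary waves. The mechanism is the one described in \cite{CA,MHO,BGG}. Each hump emits a small resonant oscillation, which stays in the bounded region between the humps if its phase satisfies a quantization condition. Two conservation laws tie the distance between humps to the amplitude of this oscillation, so that the condition can be met by an intermediate value argument. We only need to know that the amplitude does not vanish identically. This we deduce from the poles, at imaginary values of the parameter, of a series for the unstable solution.

The equations considered are
\begin{equation}\label{kh}
u_t+u_{xxx}+a|u|^2u_x+b\,u^2\bar u_x=ig|u|^2u,\qquad a,b,g\in\R .
\end{equation}
A further term $i\gamma u_{xx}$ on the right is removed by the substitution $u=e^{i\gamma x/3+i\omega_0t}v(x-c_0t,t)$, with suitable $\omega_0,c_0$, which replaces $g$ by $g-(a-b)\gamma/3$. Thus \eqref{kh} covers every Kodama--Hasegawa equation with real coefficients and nonzero third-order dispersion. After $x\mapsto-x$, the TNLS is the case $a=b=0$, $g=1$. The case $g=0$ is the complex modified KdV equation.

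A \emph{solitary wave} is a solution $u=e^{i\omega t}\Phi(x-ct)$ with $\omega,c\in\R$ and $0\ne\Phi\in H^1(\R)$, so that
\begin{equation}\label{prof}
\Phi'''-c\Phi'+i\omega\Phi+a|\Phi|^2\Phi'+b\,\Phi^2\bar\Phi'=ig|\Phi|^2\Phi .
\end{equation}
Choose a carrier wavenumber $k$ such that $\rho:=6k/((a-b)k-g)>0$. For $\ve>0$ put
\begin{equation}\label{ansatz}
\kappa=3k\ve,\quad c=\kappa^2-3k^2,\quad \omega=-2k(k^2+\kappa^2),\quad \Phi(y)=\sqrt\rho\,\kappa\, e^{iky}U(\kappa y).
\end{equation}
With $\La=1/\ve$ and $(\alpha,\beta)=(\rho a,\rho b)$, Eq.~\eqref{prof} becomes
\begin{equation}\label{U}
(\partial_x+i\La)(U''-U)+2i\La|U|^2U+\alpha|U|^2U'+\beta U^2\bar U'=0 .
\end{equation}
The formal limit $\ve=0$ is solved by $\sech x$. If $g\neq0$, every small $k$ with $kg<0$ gives $\rho>0$ and $|\alpha|,|\beta|<2$. For the TNLS every $k<0$ gives $\alpha=\beta=0$.

\begin{theorem}\label{A}
Let $|\alpha|,|\beta|<2$. For every $N\ge2$ and $\delta>0$ there is $\ve\in(0,\delta)$ for which \eqref{U} has a smooth, exponentially decaying solution with $U(-x)=\overline{U(x)}$ and
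\[
\Big\|U-\sum_{j=1}^Ne^{i\theta_j}\sech(\cdot-x_j)\Big\|_{H^1}<\delta,\qquad x_{j+1}-x_j>1/\delta,
\]
for some real $\theta_j,x_j$. Consequently the TNLS, and every equation \eqref{kh} with $g\ne0$, has solitary waves with $N$ humps for each $N\ge2$.
\end{theorem}

\begin{theorem}\label{B}
Eq.~\eqref{kh} has a solitary wave if and only if $g\ne0$ or $a>-|b|$.
\end{theorem}

For comparison, the explicit solitons of \cite{GSB} require $a+b>0$, and also $b\ne0$ unless $g=0$.

\section{Multi-hump solitary waves}

In this section we fix $\alpha,\beta$ with
\begin{equation}\label{nd}
\alpha+\beta\ne6,\qquad \sigma:=\frac{6-\alpha+2\beta}{6-\alpha-\beta}\ne0 .
\end{equation}
This holds, with $\sigma>0$, if $|\alpha|,|\beta|<2$. The parameter $\ve$ is small. Constants $C$ depend only on $\alpha,\beta$, and $o(1)$ tends to zero with $\ve$, uniformly in the other variables.

We begin by separating the fast oscillation from the slow variables. With $V=U''-U+2|U|^2U$, Eq.~\eqref{U} reads
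\begin{equation}\label{V}
V'+i\La V=\mathcal N:=(4-\alpha)|U|^2U'+(2-\beta)U^2\bar U'.
\end{equation}
Define $X=(A,B,Z)\in\C^3$ by
\[
U=A+B-\ve Z,\qquad U'=A-B+iZ,\qquad V=(\La+\ve)Z .
\]
Then
\begin{equation}\label{sys}
A'=A+G_1(X),\qquad B'=-B+G_2(X),\qquad Z'=-i\La Z+\ve G_3(X),
\end{equation}
where $G_3=\mathcal N/(1+\ve^2)$ and
\[
G_1=-|U|^2U+\tfrac12\ve(\ve-i)G_3,\qquad G_2=|U|^2U+\tfrac12\ve(\ve+i)G_3 .
\]
The $G_j$ are homogeneous cubic polynomials in $X,\bar X$, with coefficients smooth up to $\ve=0$. In particular
\begin{equation}\label{lip}
|G(X)-G(Y)|\le C(|X|+|Y|)^2|X-Y| .
\end{equation}
The soliton $\sech x$ corresponds to
\[
X_0=(A_0,B_0,0),\qquad A_0=\frac{e^{-x}}{2\cosh^2x},\qquad B_0=\frac{e^{x}}{2\cosh^2x}.
\]

The system is invariant under $X\mapsto e^{i\theta}X$ and under $X(x)\mapsto RX(-x)$, where $R(A,B,Z)=(\bar B,\bar A,\bar Z)$. The latter symmetry is $U(x)\mapsto\overline{U(-x)}$. Suppose that a solution decays at $-\infty$ and that, after multiplication by a phase, it reaches a fixed point of $R$. By uniqueness it continues as its own mirror image, and so gives a solitary wave. We call this \emph{closing by reflection}.

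Next we find two first integrals; they reflect the two conservation laws of \eqref{kh} used in \cite{L}. Set
\begin{gather*}
r=|U|^2,\qquad q=\Im(\bar UU'),\qquad s=\tfrac13(\alpha+\beta),\qquad d=\tfrac13(\alpha-2\beta),\\
M=U''-U+srU,\qquad h=\tfrac12\big(|U'|^2-r+\tfrac s2r^2\big).
\end{gather*}
Since $rU'-U^2\bar U'=2iqU$, Eq.~\eqref{U} is
\[
M'+i\La M+i\big(\La(2-s)r+2dq\big)U=0 .
\]
Multiply by $\bar U$ and by $\bar M$ and take real parts; multiply by $\bar U'$ and take the imaginary part. Using $\Im(\bar UM)=q'$, $\Re(\bar U'M)=h'$ and $\Im(\bar U''M)=(1-sr)q'$, we get
\begin{gather*}
\big(\Re(\bar UM)-h-\La q\big)'=0,\qquad \big(\tfrac12|M|^2+dq^2\big)'+\La(2-s)rq'=0,\\
\big(\Im(\bar U'M)-q+drq+\La h+\tfrac14\La(2-s)r^2\big)'+\beta rq'=0 .
\end{gather*}
As $s\neq2$, the following quantities are conserved:
\begin{align*}
J&=q-\ve\big(\Re(\bar UM)-h\big),\\
H&=h+\tfrac14(2-s)r^2+\ve\big(\Im(\bar U'M)-q+drq\big)-\frac{\ve^2\beta}{2-s}\big(\tfrac12|M|^2+dq^2\big).
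\end{align*}
We have $\ve M=(1+\ve^2)Z-\ve(2-s)rU$. Hence $J$ and $H$ are phase-invariant polynomials in $X,\bar X$ with coefficients smooth up to $\ve=0$, and at $\ve=0$
\[
J=2\Im(A\bar B),\qquad H=-2\Re(A\bar B)+\tfrac12|A+B|^4-\tfrac\sigma2|Z|^2 .
\]
Their quadratic parts are conserved by the linear part of \eqref{sys}, so they are combinations of $A\bar B$, $\bar AB$ and $|Z|^2$. A complex linear combination of $H$ and $J$ therefore gives a first integral
\begin{equation}\label{I}
I=A\bar B+\lambda_\ve|Z|^2+I_4(X),\qquad \lambda_\ve=\tfrac\sigma4+O(\ve),
\end{equation}
where $I_4=O(|X|^4)$ near $0$ and $I_4=-\frac14|A+B|^4$ at $\ve=0$. All the solutions of \eqref{sys} used below satisfy $I=0$.

The top of a hump is described by one complex parameter.

\begin{lemma}\label{peak}
\emph{(a)} Near $X_0(0)=(\frac12,\frac12,0)$, the set $\{B=\bar A,\ I=0\}$ is a graph $P(Z)=(A(Z),\overline{A(Z)},Z)$. The map $P$ is continuous in $(\ve,Z)$ and uniformly Lipschitz in $Z$.

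\emph{(b)} If a solution $X$ is close enough to $X_0$ on $[-1,1]$, there is a unique small pair $(x_*,\theta_*)$ such that $e^{-i\theta_*}X(x_*)$ satisfies $B=\bar A$. It depends continuously on $\ve$ and $X$, and $|x_*|+|\theta_*|\le C|A(0)-\bar B(0)|$.
\end{lemma}

\begin{proof}
For $\ve=0$ and $B=\bar A$ we have $I=A^2+\frac\sigma4|Z|^2-4(\Re A)^4$. Its differential in $A$ at $X_0(0)$ is $\xi\mapsto-\bar\xi$, and (a) follows from the implicit function theorem.

For (b), the equations for $A$ and $B$ do not contain $\La$. Hence the differential of $(x,\theta)\mapsto e^{-i\theta}A(x)-e^{i\theta}\bar B(x)$ near $(0,0)$ is uniformly close to the invertible map $(x,\theta)\mapsto-x-i\theta$.
\end{proof}

We say that $X$ has a \emph{peak} at $x$, with parameter $Z$, if $X(x)=e^{i\theta}P(Z)$ for some $\theta$. A solution closes by reflection at a peak whose parameter is real. It also closes at a point where
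\begin{equation}\label{valley}
|A|=|B|\neq0,\qquad Z^2/(AB)>0 ,
\end{equation}
because a phase then makes $Z$ real and $AB$ positive.

We now construct the solution decaying at $-\infty$. It will be useful later to allow complex $\La$. Put $m_n=2n+1$ and define rational functions $c_n(\La)$ by $c_0=1$ and
\begin{equation}\label{rec}
(m_n+i\La)(m_n^2-1)c_n(\La)=-\!\!\!\sum_{j+l+p=n-1}\!\!\!(2i\La+\alpha m_j+\beta m_p)\,c_j(\La)c_l(\La)c_p(-\La).
\end{equation}
Let $\mathcal D$ be the set of $\La\in\C$ with $|\La-im|>\frac12$ for all odd integers $m$. On $\mathcal D$ we have $|2i\La+\alpha m_j+\beta m_p|\le Cm_n|m_n+i\La|$. So $|c_n(\pm\La)|$ is dominated by the $n$-th Taylor coefficient of the analytic solution $y(z)$ of $y=1+Czy^3$. Hence
\begin{equation}\label{F}
F(\La;\mu,\nu)=\sum_{n\ge0}c_n(\La)\mu^{n+1}\nu^n
\end{equation}
converges for small $\mu,\nu$, uniformly in $\La\in\mathcal D$. For real $\La$ we have $c_n(-\La)=\overline{c_n(\La)}$, and \eqref{rec} says that $F(\La;\mu e^x,\bar\mu e^x)$ solves \eqref{U} while $|\mu|e^x$ is small.

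\begin{lemma}\label{unst}
There is a solution $X^u$ of \eqref{sys} on $(-\infty,1]$, continuous in $\ve$, with $I=0$, $X^u(0)=P(\zeta)$ for some $\zeta=\zeta(\ve)$, and
\[
X^u-X_0=o(1)e^{x},\qquad Z^u=O(\ve^2e^{3x}),\qquad (Z^u)'=O(\ve).
\]
Near $-\infty$, $U^u=F(\La;\mu e^x,\bar\mu e^x)$ with $\mu=2+o(1)$.
\end{lemma}

\begin{proof}
Start with $U=F(\La;2e^x,2e^x)$ on $x\le-K$, where $K$ is large and fixed. As $\La\to\infty$, \eqref{rec} tends to the recursion for $U''-U+2U^3=0$, so $c_n\to(-1/4)^n$. By dominated convergence, $U-\sech$ and its derivative are $o(1)e^x$. By \eqref{V}, the coefficients of the series of $V$ are those of $\mathcal N$ divided by $m_n+i\La$. Thus $V=O(\ve e^{3x})$, which gives the estimates for $x\le-K$.

On $[-K,2]$, as long as $X$ is bounded, \eqref{sys} gives $Z=O(\ve)$, and $(A,B)$ solves its limiting system up to $O(\ve)$. Gronwall's inequality yields $X-X_0=o(1)$ on this interval. Then $V$, $U''$ and $\mathcal N'$ are bounded, and one integration by parts in Duhamel's formula for \eqref{V} gives $V=O(\ve)$. Hence $Z=O(\ve^2)$ and $Z'=O(\ve)$.

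Decay at $-\infty$ implies $I=0$. A translation and a rotation of size $o(1)$, given by Lemma~\ref{peak}, put the peak at $x=0$ with phase zero.
\end{proof}

Let $X^s(x)=RX^u(-x)$. It decays at $+\infty$ and $X^s(0)=P(\bar\zeta)$. The continuous function
\[
\eta(\ve)=\Im\zeta(\ve)=O(\ve^2)
\]
measures the oscillation emitted by one hump. If $\eta=0$, then $X^u$ closes at its first peak. Otherwise we have to follow it further. The next two lemmas describe the descent from a peak and the ascent to the following one.

\begin{lemma}\label{down}
Let $0<|w|\le\ve$, $\ell=\log\big(4/(\sqrt{|\sigma|}\,|w|)\big)$, and let $X$ solve \eqref{sys} with $X(0)=P(\bar\zeta+w)$. Then $|X-X^s|\le C|w|^{1/2}$ on $[0,\ell+1]$. There is $T=\ell+o(1)$, continuous in $(\ve,w)$, such that $|A(T)|=|B(T)|$ and
\begin{gather*}
B(T)=2e^{-T}(1+o(1)),\qquad A(T)=-\sgn\sigma\cdot2e^{-T}(1+o(1)),\\
Z(T)=we^{-i\La T}(1+o(1)).
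\end{gather*}
\end{lemma}

\begin{proof}
On $[0,\ell+1]$ we have $|w|\le Ce^{-x}$. Fix a large $K$, and let $[0,\tau]$ be the maximal subinterval on which $|X|\le Ke^{-x}$. We take $\ve$ small depending on $K$, and mark constants that depend on $K$.

Put $D=X-X^s$, so that $|D(0)|\le C|w|$ and $D_Z(0)=w$. By \eqref{lip}, the nonlinear terms in the equation for $D$ are at most $C_Ke^{-2x}|D|$. Gronwall's inequality gives $|D|\le C_K|w|e^x$. Inserting this in Duhamel's formula for the last two components,
\begin{equation}\label{DB}
|D_B|\le C_K|w|(1+x)e^{-x},\qquad |D_Z-we^{-i\La x}|\le C_K\ve|w| .
\end{equation}
Since $|w|\ell=o(1)$ and $\frac12e^{-x}\le B_0\le2e^{-x}$, it follows that $B=B_0(1+o(1))$ and $|Z|\le Ce^{-x}$.

For $x\le\ell/4$ we have $|D_A|\le C_K|w|e^x=o(1)e^{-x}$. For $x\ge\ell/4$ the relation $I=0$ gives
\[
|A|\le Ce^x|Z|^2+C_Ke^{-3x}\le(C+o(1))e^{-x}.
\]
Thus $|X|\le Ce^{-x}$ on $[0,\tau]$, with $C$ independent of $K$. Choosing $K>C$ we get $\tau=\ell+1$. Moreover $|D|\le C\min(|w|e^x,e^{-x})\le C|w|^{1/2}$.

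On $[\ell-1,\ell+1]$, Eqs.~\eqref{DB} and \eqref{I} and the bound on $Z^s$ give
\[
B=2e^{-x}(1+o(1)),\quad Z=we^{-i\La x}(1+o(1)),\quad A\bar B=-\tfrac\sigma4|w|^2(1+o(1)).
\]
Hence $|A/B|=e^{2(x-\ell)}(1+o(1))$, while \eqref{sys} gives $(\log|A/B|)'=2+o(1)$. So $|A|=|B|$ at exactly one point $T$ of this interval, and $T$ has the stated properties.
\end{proof}

\begin{lemma}\label{up}
The solution of Lemma~\ref{down} has another peak at a point $L=2\ell+o(1)$, with parameter $\zeta+w'$, where
\begin{equation}\label{wprime}
w'=-\sgn\sigma\cdot we^{-i\La L}(1+o(1)).
\end{equation}
Both $L$ and $w'$ are continuous in $(\ve,w)$. On $[T,L]$ the solution is within $C|w|$ of a rotated copy of $X^u$, translated by $L+O(|w|)$.
\end{lemma}

\begin{proof}
For large negative $x$ we have $A^u=2e^x(1+o(1)+O(e^{2x}))$ and $(\log|A^u|)'=1+O(e^{2x})$. Hence there are unique $T'=T+o(1)$ and $e^{i\theta}=-\sgn\sigma+o(1)$ with $A(T)=e^{i\theta}A^u(-T')$.

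Put $D(x)=e^{-i\theta}X(x+T+T')-X^u(x)$ for $-T'\le x\le1$. Then
\[
D_A(-T')=0,\quad |D(-T')|\le C|w|,\quad D_Z(-T')=-\sgn\sigma\cdot we^{-i\La T}(1+o(1)).
\]
As long as $|D|\le|w|^{3/4}$, Duhamel's formula and \eqref{lip} give
\[
|D(x)|\le C|w|+C\int_{-T'}^xe^{-y}\big(e^{2y}+|w|^{3/2}\big)|D(y)|\,dy .
\]
The weight has bounded integral because $e^{T'}\le C/|w|$. So $|D|\le C|w|$ on all of $[-T',1]$. The third equation of \eqref{sys} now gives
\[
D_Z(x)=D_Z(-T')e^{-i\La(x+T')}+O(\ve|w|).
\]
By Lemma~\ref{peak}, $X^u+D$ has a peak at some $x_*=O(|w|)$, with phase $\theta_*=O(|w|)$. Its parameter is $e^{-i\theta_*}(Z^u+D_Z)(x_*)$, and $e^{-i\theta_*}Z^u(x_*)=\zeta+O(\ve|w|)$ by Lemma~\ref{unst}. This proves \eqref{wprime} with $L=T+T'+x_*$. Each quantity was determined uniquely by a nondegenerate equation, which gives continuity.
\end{proof}

We can now impose the quantization conditions.

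\begin{lemma}\label{glue}
Assume \eqref{nd}, and assume that $\eta$ does not vanish identically on any interval $(0,\ve_0)$. Then solutions as in Theorem~\ref{A} exist for every $N\ge2$ and $\delta>0$.
\end{lemma}

\begin{proof}
Fix a small $\ve_0<\delta$. Where $\eta\ne0$, write the parameter of the $j$-th peak of $X^u$ as $\bar\zeta+2i\eta z_j$, so that $z_1=1$. Suppose that $z_j$ belongs to
\[
\mathcal A=\{z:\ \Im z\ge0,\ 0.9\le|z|\le1.1\}.
\]
Then Lemmas~\ref{down} and \ref{up} apply with $w=2i\eta z_j$. They define $T_j$, $L_j$ and the next peak, and they give
\begin{gather}
z_{j+1}=1+y_je^{i\psi_j},\qquad y_j=|z_j|(1+o(1)),\label{step}\\
\psi_j=\arg z_j-\La L_j+\text{const}+o(1),\label{psi}\\
L_j=L_1-2\log|z_j|+o(1),\qquad 2T_j=L_j+o(1).\label{Lj}
\end{gather}
At distance $T_j$ after the $j$-th peak we have $|A|=|B|$, and $Z^2/(AB)$ has the argument
\begin{equation}\label{phi}
\varphi_j=2\arg z_j-2\La T_j+\arg\sigma+o(1).
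\end{equation}
Here $\arg z_j\in[0,\pi]$. The error terms are principal arguments of continuous factors close to $1$, so $\psi_j$ and $\varphi_j$ are continuous real functions of $\ve$ wherever $z_j\in\mathcal A$ is continuous.

If $\varphi_j\in2\pi\mathbb Z$, then \eqref{valley} holds and the solution closes with $2j$ humps. If $\Re z_{j+1}=\frac12$, the parameter of peak $j+1$ is real and the solution closes with $2j+1$ humps.

We claim that there are compact intervals $(0,\ve_0)\supset\mathcal I_1\supset\mathcal I_2\supset\dots$ with the following properties:
\begin{itemize}
\item on $\mathcal I_j$ we have $\eta\ne0$, and $z_1,\dots,z_j$ are continuous with values in $\mathcal A$;
\item both $\La L_j$ and $2\La T_j$ have oscillation at least $10\pi$ on $\mathcal I_j$.
\end{itemize}

For $j=1$, take a component of $\{\ve\in(0,\ve_0):\eta\ne0\}$. At its left end $\eta\to0$, either by continuity or because $\ve\to0$. So $\La L_1$ and $\La T_1$ tend to infinity there, and $\mathcal I_1$ exists.

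Given $\mathcal I_j$, by \eqref{psi} there is a subinterval $\mathcal I_j'$ on which $\psi_j$ stays in some $[2\pi n,2\pi n+\pi]$ and takes both end values. By \eqref{step}, $\Im z_{j+1}\ge0$ on $\mathcal I_j'$, and $z_{j+1}$ passes from a real value at least $1.8$ to a real value of modulus at most $0.2$. Choose $\mathcal I_{j+1}\subset\mathcal I_j'$ on which $|z_{j+1}|$ stays in $[0.9,1.1]$ and takes both end values.

On $\mathcal I_1'\supset\mathcal I_{j+1}$ the oscillation of $\La L_1$ is at most $2\pi$, by \eqref{psi}. By \eqref{Lj}, both $\La L_{j+1}$ and $2\La T_{j+1}$ exceed $\La L_1+\La/10$ where $|z_{j+1}|=0.9$. Both are less than $\La L_1-\La/10$ where $|z_{j+1}|=1.1$. Their oscillations are therefore at least $1/(5\ve_0)-2\pi>10\pi$. This proves the claim.

By \eqref{phi}, $\varphi_j$ takes a value in $2\pi\mathbb Z$ on $\mathcal I_j$. Also $\Re z_{j+1}$ takes the value $\frac12$ on $\mathcal I_j'$. We obtain symmetric solutions with any number $N\ge2$ of peaks, whose two tails are copies of $X^u$ and $X^s$.

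Consecutive peaks are at distance $2\log(1/|\eta|)+O(1)$, which is large. On the half-gaps adjacent to the peak $x_j$, the solution differs from a rotated copy of $X_0(\cdot-x_j)$ by $o(1)e^{-|x-x_j|}+O(|\eta|^{1/2})$. On the two tails only the first error term is present. Since $|\eta|\log(1/|\eta|)=o(1)$, these errors are small in $L^2$. As $U$ and $U'$ are linear in $X$, the $H^1$ estimate follows if $\ve_0$ is small enough in terms of $N$ and $\delta$.
\end{proof}

It remains to check the hypothesis on $\eta$. The argument combines analytic continuation with a sign property, as in the work of Amick and McLeod \cite{AM} on a real fourth-order equation; here the continuation is in the parameter $\La$.

\begin{lemma}\label{nonzero}
If $|\alpha|,|\beta|<2$, then $\eta$ does not vanish identically on any interval $(0,\ve_0)$.
\end{lemma}

\begin{proof}
\emph{Step 1: $c_n$ has a pole at $\La=im_n$ for every $n\ge1$.}
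Let $m=m_n$. For $1\le n'<n$ the values $c_{n'}(\pm im)$ are finite, and \eqref{rec} reads
\begin{multline*}
(m\mp m_{n'})(m_{n'}^2-1)c_{n'}(\pm im)\\
=-\sum_{j+l+p=n'-1}\big(2m\mp(\alpha m_j+\beta m_p)\big)c_j(\pm im)c_l(\pm im)c_p(\mp im).
\end{multline*}
Since $m_j+m_p<m$, all the factors $2m\mp(\alpha m_j+\beta m_p)$ are positive. By induction $(-1)^{n'}c_{n'}(\pm im)>0$. For $n'=n$ the terms of the sum again have one sign. So the right side of \eqref{rec} is nonzero at $\La=im$, where the factor on the left vanishes.

\emph{Step 2: a holomorphic family of solutions.}
Let $E$ be the space of continuous $f:\R\to\C$ with $\sup e^{x/2}|f(x)|<\infty$, and let $E^1=\{f:f,f'\in E\}$. Write $\check f(x)=f(-x)$. The trilinear map $(f_1,f_2,f_3)\mapsto f_1f_2\check f_3$ is bounded on $E$. If $\mathcal G$ is convolution with $\frac12e^{-|x|}$, then $\mathcal G=(1-\partial^2)^{-1}$ and $\partial\mathcal G$ are bounded from $E$ to $E^1$. For $\Im\La>-\frac14$ the operator
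\[
(\partial+i\La)^{-1}f=-\int_0^\infty e^{i\La y}f(\cdot+y)\,dy
\]
is holomorphic in $\La$ and has norm at most $4$ on $E$. Hence
\[
\mathcal G(\partial+i\La)^{-1}=(i\La)^{-1}\big(\mathcal G-\partial\mathcal G(\partial+i\La)^{-1}\big)
\]
has norm $O(1/|\La|)$ from $E$ to $E^1$. Consider in $E^1$ the equation
\begin{equation}\label{fix}
U=2\mathcal G(U^2\check U)-\mathcal G(\partial+i\La)^{-1}\big((4-\alpha)U\check UU'+(2-\beta)U^2(\check U)'\big).
\end{equation}

Without the last term it is solved by $S=\sech$, with linearization $f\mapsto f-\mathcal G(4S^2f+2S^2\check f)$. The function $\mathcal G(4S^2f+2S^2\check f)$ and its first two derivatives are bounded by $C\|f\|_Ee^{-|x|}$. So the linearization is a compact perturbation of the identity, and the elements of its kernel decay. The even part of such an element solves $f''-f+6S^2f=0$, whose decaying solutions are multiples of the odd function $S'$. The odd part solves $f''-f+2S^2f=0$, whose decaying solutions are multiples of the even function $S$. Thus the kernel is trivial and the linearization is invertible.

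By the contraction principle there is $\La_0$ such that, for $\La$ in
\[
\Omega=\{\Im\La>-\tfrac14,\ |\La|>\La_0\},
\]
Eq.~\eqref{fix} has a unique solution $U_\La$ in a fixed small ball around $S$. It is holomorphic in $\La$, and $\|U_\La-S\|_{E^1}=O(1/|\La|)$.

\emph{Step 3: contradiction.}
Suppose that $\eta=0$ for all small $\ve$. Then $U^u$ extends to $\R$ with $\check U^u=\overline{U^u}$. By Lemma~\ref{unst}, $U^u\to S$ in $E^1$ and $V^u\in E$. Since $1-\partial^2$ and $\partial+i\La$ are injective on $E$, $U^u$ solves \eqref{fix}. So $U^u=U_\La$ for large positive $\La$.

The map $(\mu,\nu)\mapsto(F(\La;\mu,\nu),F(-\La;\nu,\mu))$ is the identity up to cubic terms, uniformly in $\La\in\mathcal D$. It has a local inverse on a fixed polydisc, holomorphic also in $\La$. Fix a large $K$ and then increase $\La_0$. Applying this inverse to $(U_\La(-K),U_\La(K))$, we obtain holomorphic functions $\mu(\La),\nu(\La)$ on $\Omega\cap\mathcal D$ with
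\begin{equation}\label{munu}
|\mu-\sech K|\le\tfrac12\sech K,\qquad|\nu-\sech K|\le\tfrac12\sech K .
\end{equation}
For large positive $\La$, the last statement of Lemma~\ref{unst} and the injectivity of the map give
\begin{equation}\label{ident}
U_\La(x-K)=F(\La;\mu e^x,\nu e^x),\qquad U_\La(K-x)=F(-\La;\nu e^x,\mu e^x)
\end{equation}
for all $x\le0$. By the identity theorem, \eqref{ident} holds on the component of $\Omega\cap\mathcal D$ that contains these $\La$. For every large odd $m$, this component contains the circle $\Gamma=\{|\La-im|=\frac34\}$.

The left sides of \eqref{ident} are holomorphic inside $\Gamma$. Multiply the first identity by $\La^p$, $p\ge0$, integrate over $\Gamma$, and compare the powers of $e^x$. This gives $\oint_\Gamma\La^pc_n\mu^{n+1}\nu^n\,d\La=0$ for all $n,p\ge0$. Hence each $c_n\mu^{n+1}\nu^n$ extends holomorphically inside $\Gamma$. In particular $\mu$ does, and so does $\nu$ by the second identity. By \eqref{munu} and the maximum principle, these two extensions have no zeros. Therefore no $c_n$ has a pole at $im$, contrary to Step~1.
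\end{proof}

Lemmas~\ref{glue} and \ref{nonzero}, together with \eqref{ansatz}, prove Theorem~\ref{A}.

\section{Further results and conclusions}

The waves just constructed account for all equations \eqref{kh} with $g\ne0$. We now treat the remaining equations, and then comment on the solutions found.

\subsection{The complex modified KdV equation}
Let $g=0$. To prove Theorem~\ref{B} we must show that solitary waves exist exactly when $a>-|b|$.

If $a+b>0$, then $\Phi=\sqrt{6/(a+b)}\,\sech$ solves \eqref{prof} with $c=1$, $\omega=0$. If $a+b\le0$ and $a>-|b|$, then $b<0$ and $a>b$. Taking $k=1$ we get $\rho=6/(a-b)>0$, $\alpha-\beta=6$ and $\beta\ne0$, so \eqref{nd} holds. If $\eta(\ve)=0$ for some $\ve$, then $X^u$ closes at its first peak. Otherwise Lemma~\ref{glue} applies. In both cases there is a solitary wave.

Now let $a\le-|b|$, that is, $a+b\le0$ and $a-b\le0$. We use a complex, travelling-wave version of Tao's comparison between the centres of mass and of energy \cite{T}; see also \cite{KS}. Suppose that $0\ne\Phi\in H^1$ solves \eqref{prof}. By the equation, $\Phi$ belongs to every $H^n$. In this subsection set
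\begin{gather*}
r=|\Phi|^2,\qquad q=\Im(\bar\Phi\Phi'),\qquad s=\tfrac13(a+b),\qquad d=\tfrac13(a-2b),\\
M=\Phi''-c\Phi+sr\Phi,\qquad Q=\Phi''+\tfrac s2r\Phi,\\
\mathcal M=\int r,\qquad \mathcal E=\int\big(|\Phi'|^2-\tfrac s2r^2\big).
\end{gather*}
The equation is $M'+i(\omega+2dq)\Phi=0$. Multiply it by $\bar\Phi$, $\bar M$ and $\bar\Phi'$, take real parts and integrate, using the decay at infinity:
\begin{gather*}
\Re(\bar\Phi M)=\tfrac12\big(|\Phi'|^2-cr+\tfrac s2r^2\big),\qquad \tfrac12|M|^2+\omega q+dq^2=0,\\
\Re\int\bar\Phi''M=\int(\omega q+2dq^2).
\end{gather*}
Integration of the first identity gives $c\mathcal M=-3\mathcal E$. Eliminating $\omega$ from the other two gives
\[
\int\big(\tfrac12|M|^2+\Re(\bar\Phi''M)-dq^2\big)=0 .
\]
Direct expansion shows that
\[
\tfrac12|M|^2+\Re(\bar\Phi''M)=\tfrac32|Q|^2+\big(\tfrac s2r-2c\big)\Re(\bar\Phi Q)-\tfrac18s^2r^3+\tfrac12c^2r .
\]
Integration by parts and $r|\Phi'|^2=\frac14(r')^2+q^2$ give
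\[
\Re\int\bar\Phi Q=-\mathcal E,\qquad \Re\int r\bar\Phi Q=\int\big(\tfrac s2r^3-\tfrac34(r')^2-q^2\big).
\]
Combining these relations, we obtain
\[
\frac32\Big(\int|Q|^2-\frac{\mathcal E^2}{\mathcal M}\Big)+\frac{s^2}8\int r^3=\frac{a+b}8\int(r')^2+\frac{a-b}2\int q^2 .
\]
The right side is nonpositive, and the bracket on the left is nonnegative by the Cauchy--Schwarz inequality. Hence $s=0$, and $Q=\Phi''$ is a constant multiple of $\Phi$. This is impossible for $0\ne\Phi\in L^2(\R)$, and Theorem~\ref{B} is proved.

\subsection{Quantization, families and small data}
For the two-hump waves of Theorem~\ref{A}, the condition $\varphi_1\in2\pi\mathbb Z$ reads
\[
x_2-x_1=2\pi\ve\,(n+o(1)),\qquad n\in\mathbb N .
\]
Thus, to leading order, a whole number of wavelengths of the resonant mode $e^{-i\La x}$ fits between the humps. Since $\sigma>0$, Lemma~\ref{up} also shows that neighbouring humps of $U$ have asymptotically opposite phases.

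For the TNLS, Eq.~\eqref{U} does not depend on $k$. Each admissible $\ve$ then gives, through \eqref{ansatz}, a continuous family that covers all speeds $c<0$ in \eqref{kh}. These are families of the kind described in \cite{YA}.

Finally, for fixed $k$ and $N$, Eq.~\eqref{ansatz} gives $\|\Phi\|_{H^1}^2=O(\ve)$. So whenever $g\neq0$ there are solutions of \eqref{kh}, arbitrarily small in $H^1$ and exponentially localized, whose maximum does not decay in time.

\subsection{Open questions}
The argument does not locate the admissible values of $\ve$. Proving the asymptotic description in \cite{CA} would require sharp two-sided estimates for $\eta$, which we have not given. We also say nothing about stability. The computations of \cite{YA} indicate that the two-hump waves are linearly stable but only semi-stable under the nonlinear flow, and a proof of this would be a natural next step.

\end{document}
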